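\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
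\numberwithin{equation}{section}

\begin{document}

\title[Degenerations of Fano varieties with torus actions]
{Degenerations of Fano varieties with torus actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a sharp condition for a torus action on a log Fano pair to survive in all of its degenerations. Suppose that a torus of rank $r$ acts with moment polytope $P$, and that $(r+1)P$ contains no nonzero lattice point. Then the action extends to every log canonical Fano degeneration. The constant $r+1$ is optimal and does not depend on the dimension. In particular, a toric Fano $n$-fold with $h^0(-nK)=1$ has no non-trivial klt Fano degenerations. In every dimension $n\geq 2$, we prove that almost all weighted projective spaces have no non-trivial klt degenerations. The number of exceptions with weights at most $H$ has order $H^n(\log H)^{n-1}$. Almost every exception has exactly one non-trivial klt limit, which is a binomial hypersurface.
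\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Fano variety can lose its symmetries when it degenerates, even if the limit is again a klt Fano variety. The projective plane already shows this. By the work of Manetti~\cite{Man91} and of Hacking and Prokhorov~\cite{HP10}, its klt limits are the partial smoothings of the surfaces $\pp(a^2,b^2,c^2)$ with $a^2+b^2+c^2=3abc$, and infinitely many of these are not toric. See also the examples of Ji and Moraga in~\cite{JM24}. This article asks when such a loss is impossible, and uses the answer to determine degenerations in arbitrary dimension.

For surfaces, much is known. Moraga and Z\'u\~niga proved that almost all weighted projective planes have no non-trivial klt degenerations, and they classified the degenerations of $\pp(1,1,n)$ in~\cite{MZ25}. They treat limits of smooth del Pezzo surfaces in~\cite{MZ26}. These arguments depend on the classification of surface singularities. In higher dimensions, H\"oring and Peternell classified the limits of $\pp^3$ with canonical singularities~\cite{HP24}. Limits of $\pp^n$ that are weighted projective spaces are studied by DeVleming, Li and Torres~\cite{DLT26}, and by Chen and Lee~\cite{CL26}. For a toric variety of any dimension,~\cite[Theorem 1.1]{MZ25} describes the limit provided that the limit of the toric boundary stays log canonical. Each of these higher-dimensional results places an extra condition on the limit. Our extra conditions concern only the general fiber.

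\subsection{Specialization of torus actions}

Let $T$ be a torus of rank $r\geq 1$ with character lattice $M$, acting faithfully on a log Fano pair. The action lifts canonically to the anti-log canonical ring. Hence it has a \emph{moment polytope} $P\subset M_\rr$, which contains the origin in its interior. We set
\[
P^\sharp:=(r+1)P\cap(P-P).
\]
Below, $\dd$ is the germ of a smooth curve. Log Fano degenerations are defined in Definition~\ref{def:deg}. Their central fibers may be reducible.

\begin{theorem}\label{thm:main}
Let $(\cX,\Delta)\to\dd$ be a log Fano degeneration. Let $T$ be a split torus of rank $r$ acting faithfully on the generic fiber of $(\cX,\Delta)$, with moment polytope $P$. Assume one of the following:
\begin{enumerate}
\item $P^\sharp$ contains no nonzero point of $M$; or
\item the degeneration is klt, and the interior of $P^\sharp$ contains no nonzero point of $M$.
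\end{enumerate}
Then the action extends to $(\cX,\Delta)$, and $T$ acts faithfully on every component of the central fiber.
\end{theorem}

The family need not be isotrivial, and its fibers need not be rational. The hypothesis involves neither the dimension, nor the Cartier index, nor the denominators of $\Delta$. For $r=1$, condition (1) says that the moment interval has length less than one, and the condition on $P$ in (2) says that its length is at most one. Example~\ref{ex:sharp} shows that the constant $r+1$ is optimal in both statements, for every $r$.

When $\Delta=0$, Birkar's boundedness of complements~\cite{Bir19} gives a version of the theorem with an inexplicit constant that depends on the dimension. The sharp statement needs a different argument. We twist the canonical divisor by fractional powers of characters of $T$ and count the resulting sections on a component of the central fiber. This defines a function on $M_\qq$. If the component is not invariant, then Riemann--Roch writes this function as a sum of functions that are each constant along some direction. On the other hand, the lattice condition forces it to be the indicator function of a polytope near one of the vertices. The two descriptions are incompatible.

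Several ingredients of this argument have classical sources. We lift sections as in the proof of the Koll\'ar--Shokurov connectedness theorem~\cite[Theorem 5.48]{KM98}. On toric varieties, our twists are those that appear in Thomsen's description of Frobenius direct images~\cite{Tho00}. Working modulo functions that are constant along lines is familiar from Brion's formula~\cite{Bri88}.

\subsection{Degenerations of toric varieties}

For a toric variety, the lattice condition follows from a condition on one anti-plurigenus.

\begin{theorem}\label{thm:toric}
Let $X$ be a toric Fano variety of dimension $n$.
\begin{enumerate}
\item If $h^0(X,-nK_X)=1$, then every klt Fano degeneration of $X$ becomes a product after a finite base change.
\item If $h^0(X,-(n+1)K_X)=1$, then every log canonical Fano degeneration of $X$ becomes torus equivariant after a finite base change. The torus has a dense orbit on each component of the central fiber.
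\end{enumerate}
\end{theorem}

There is no assumption on the Picard rank or on $\qq$-factoriality. By Example~\ref{ex:n-2}, one cannot replace $-nK_X$ with $-(n-2)K_X$ in (1). For weighted projective spaces, Theorem~\ref{thm:main} also gives the following test.

\begin{corollary}\label{cor:monomials}
Let $\pp(a_0,\dots,a_n)$ be well-formed. Suppose that the monomials of degree less than $a_0+\dots+a_n$ have pairwise distinct degrees. Then $\pp(a_0,\dots,a_n)$ has no non-trivial klt degenerations.
\end{corollary}

Our last theorem counts the weighted projective spaces that do degenerate, and finds all klt limits of almost all of them. Let $\mathcal{E}_n(H)$ be the set of well-formed tuples $a\in\{1,\dots,H\}^{n+1}$ for which $\pp(a)$ has a non-trivial klt degeneration.

\begin{theorem}\label{thm:wps}
Let $n\geq 2$.
\begin{enumerate}
\item There are constants $c_n,C_n>0$ such that, for all large $H$,
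\[
c_nH^n(\log H)^{n-1}\leq|\mathcal{E}_n(H)|\leq C_nH^n(\log H)^{n-1}.
\]
In particular, almost all weighted projective spaces of dimension $n$ have no non-trivial klt degenerations.
\item For all but $o(|\mathcal{E}_n(H)|)$ of the tuples $a\in\mathcal{E}_n(H)$, the following holds after permuting the weights. There is a relation $a_0+a_1=m_2a_2+\dots+m_na_n$ with positive integers $m_i$, and the only klt limit of $\pp(a)$ other than $\pp(a)$ itself is
\[
\{x_0x_1=x_2^{m_2}\cdots x_n^{m_n}\}\subset\pp(a_0,\dots,a_n,a_0+a_1).
\]
\end{enumerate}
\end{theorem}

For $n=2$, the density statement in (1) is~\cite[Theorem 1.3]{MZ25}. As in that paper, we use complements in the proof, here together with Theorem~\ref{thm:main}. The degenerations in (2) are of the kind attached to mutations of polytopes by Ilten~\cite{Ilt12} and Petracci~\cite{Pet21}. The new assertion is that there are no others.

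We do not obtain a necessary and sufficient criterion that covers every toric Fano variety. Question~\ref{q:criterion} proposes one. Our hypotheses also exclude $\pp^n$ itself.

Section~\ref{sec:prelim} fixes notation and recalls the results that we quote. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. Section~\ref{sec:toric} deduces Theorem~\ref{thm:toric} and constructs degenerations from hypersurfaces. Section~\ref{sec:wps} treats weighted projective spaces. Section~\ref{sec:examples} contains examples and questions.

\section{Preliminaries}\label{sec:prelim}

The ground field is $\cc$. For singularities of pairs we follow~\cite{KM98}, and we write $A_{X,B}(v)$ for the log discrepancy of a divisorial valuation $v$. We identify a prime divisor over a variety with its valuation.

\subsection{Degenerations}

Let $R$ be the local ring of a smooth curve at a closed point, with uniformizer $t$ and fraction field $K$. We put $\dd=\Spec R$. A \emph{finite base change} replaces $R$ by a local ring of a finite cover of the curve.

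\begin{definition}\label{def:deg}
A \emph{log Fano degeneration} consists of a flat projective morphism $\cX\to\dd$ with geometrically connected fibers and $\cX$ normal, and an effective $\qq$-divisor $\Delta$, such that:
\begin{enumerate}
\item $-(K_\cX+\Delta)$ is $\qq$-Cartier and ample;
\item $(\cX,\Delta+\cX_0)$ is log canonical, where $\cX_0=\dv(t)$; and
\item the generic fiber of $(\cX,\Delta)$ is klt.
\end{enumerate}
It is a \emph{klt degeneration} if $(\cX,\Delta+\cX_0)$ is plt.
\end{definition}

The central fiber $\cX_0$ is reduced. In the klt case it is also normal and irreducible. A finite base change preserves both notions and does not change $\cX_0$; see~\cite[Chapter 2]{Kol23}.

A \emph{degeneration of} a complex Fano variety $X$ is a log Fano degeneration with $\Delta=0$ whose generic fiber becomes $X_K$ after a finite base change. We always make this base change. We call $\cX_0$ the \emph{limit}, and we call the degeneration \emph{trivial} if $\cX_0\simeq X$. If $X$ has Picard rank one and $(\cX,\cX_0)$ is plt, then $-K_\cX$ is automatically ample. Indeed, $\cX_0$ is then prime and principal, so $-K_\cX$ is $\qq$-linearly equivalent to a positive multiple of any ample divisor.

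\subsection{Moment polytopes}

Let $(X,\Delta)$ be a geometrically integral klt log Fano pair over $K$. Let $T=\Spec K[M]$ act faithfully on it, and let $N$ be the dual lattice of $M$. Then $X$ has an invariant dense open subset of the form $U\times T$; see, e.g.,~\cite{AH06}. We put $F=K(U)$, so that $K(X)$ is the fraction field $F(M)$ of $F[M]=\bigoplus_{m\in M}F\chi^m$. Every prime divisor of $T_F=\Spec F[M]$ is a prime divisor of $X$.

For $\xi\in N$, let $v_\xi$ be the valuation given by
\[
v_\xi\Big(\sum c_m\chi^m\Big)=\min\{\langle m,\xi\rangle\mid c_m\neq 0\}.
\]
Fix a basis $\chi_1,\dots,\chi_r$ of characters and a nonzero rational top form $\omega_U$ on $U$. The form $\omega=\omega_U\wedge\dlog\chi_1\wedge\dots\wedge\dlog\chi_r$ is $T$-invariant. The space $H^0(X,-k(K_X+\Delta))$ is spanned by sections $f\omega^{-k}$ with $f\in F\chi^m$ for some $m$. We say that such a section has \emph{weight} $m$.

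\begin{definition}
The \emph{moment polytope} $P$ is the convex hull of the points $m/k$, where $m$ runs over the weights of $H^0(X,-k(K_X+\Delta))$ and $k$ is sufficiently divisible.
\end{definition}

The next formula is standard. It also shows that $P$ does not depend on $k$.

\begin{lemma}\label{lem:moment}
For $0\neq\xi\in N$ we have $A_{X,\Delta}(v_\xi)=-\min_{u\in P}\langle u,\xi\rangle$. In particular, $0\in\Int P$.
\end{lemma}

\begin{proof}
We may assume that $\xi$ is primitive. Then $\omega$ has a simple pole along $v_\xi$. Hence the section $f\omega^{-k}$ vanishes along $v_\xi$ to order
\begin{equation}\label{eq:order}
v_\xi(f)+kA_{X,\Delta}(v_\xi).
\end{equation}
The linear system is base point free, so the minimum of these orders is zero. This is the formula. The last claim holds because the pair is klt.
\end{proof}

\subsection{Invariant valuations}

\begin{definition}
A valuation $v$ of $F(M)$ is \emph{invariant} if $v(\sum c_m\chi^m)=\min_m v(c_m\chi^m)$ for all $c_m\in F$.
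\end{definition}

\begin{lemma}\label{lem:extend}
Let $(\cX,\Delta)\to\dd$ be a log Fano degeneration with a faithful action of $T$ on its generic fiber. The action extends to $(\cX,\Delta)$ if and only if all components of $\cX_0$ define invariant valuations. In that case $T$ acts faithfully on each component.
\end{lemma}

\begin{proof}
Let $X$ be the generic fiber and let $k$ be sufficiently divisible. Inside $H^0(X,-k(K_X+\Delta))$, the $R$-module $H^0(\cX,-k(K_\cX+\Delta))$ is cut out by one inequality for each component of $\cX_0$. If these valuations are invariant, the module is graded by $M$. Since $\cX$ is the $\Proj$ of the ring formed by these modules, the action extends.

Conversely, an extended action preserves each component $w$ of $\cX_0$. So the sections that vanish along $w$ to at least a given order form a graded submodule. Every element of $F[M]$ is the quotient of a section by a section of pure weight. Hence $w$ is invariant. Finally, $t^{-w(\chi^m)}\chi^m$ restricts to a nonzero function of weight $m$ on the component, which gives faithfulness.
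\end{proof}

Now let $O$ be a discrete valuation ring, essentially of finite type over $\cc$, with fraction field $F$, uniformizer $\tau$ and residue field $\kappa$. We consider prime divisors over $(\pp^1_O)^r$, where the factors have coordinates $\chi_i$. Such a divisor $v$ is \emph{horizontal} if $v(\tau)=0$, and \emph{vertical} otherwise.

We write $A^\tor(v)$ for the log discrepancy with respect to the sum of the toric boundary and the closed fiber. This sum is a reduced snc divisor. It is the polar divisor of
\begin{equation}\label{eq:Omega}
\Omega=dy_1\wedge\dots\wedge dy_d\wedge\dlog\tau\wedge\dlog\chi_1\wedge\dots\wedge\dlog\chi_r,
\end{equation}
where $y_1,\dots,y_d\in O$ lift a transcendence basis of $\kappa$. The log canonical places of a reduced snc pair are the monomial valuations along its strata. Therefore:
\begin{itemize}
\item $A^\tor(v)\geq 0$, with equality if and only if $v$ is invariant; and
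\item $A^\tor(v)=1$ if $v$ is a prime divisor of $T_F$.
\end{itemize}
On any normal birational model we put $B^\tor=-\dv(\Omega)$.

\subsection{Vanishing and complements}

We use Kawamata--Viehweg vanishing in the following form~\cite[Theorem 1-2-3]{KMM87}. Let $W$ be regular and projective over $O$, or over a field of characteristic zero. Let $D$ be a divisor with $D\sim_\qq K_W+L+\Theta$, where $L$ is ample and $\Theta$ has snc support and coefficients in $[0,1)$. Then $H^i(W,D)=0$ for $i>0$.

The following special case of~\cite[Theorem 1.8]{Bir19} is needed only in Section~\ref{sec:wps}.

\begin{theorem}[Birkar]\label{thm:birkar}
For each $n$ there is a positive integer $I$ with the following property. For every klt degeneration $\cX\to\dd$ of relative dimension $n$ with $\Delta=0$, there is a divisor $\Gamma\geq 0$ such that $(\cX,\cX_0+\Gamma)$ is log canonical and $I(K_\cX+\cX_0+\Gamma)\sim 0$.
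\end{theorem}

\section{Specialization of torus actions}\label{sec:main}

We prove Theorem~\ref{thm:main} by localizing at a valuation of the field of invariants. This reduces it to a statement in relative dimension $r$, at the cost of allowing negative coefficients in the boundary. We start with an elementary lemma.

\begin{lemma}\label{lem:corner}
Let $C\subset M_\rr$ be the interior of a full-dimensional polytope, and let $u$ be a vertex of that polytope. Let $\varphi_1,\dots,\varphi_q\colon M_\qq\to\qq$ be functions such that each $\varphi_i$ is invariant under translation by some line $\qq d_i\neq 0$. Then $\varphi=\sum\varphi_i$ does not agree with the indicator function of $C$ on any neighborhood of $u$.
\end{lemma}

\begin{proof}
Suppose that it does. Choose a linear form $\lambda$ with $\lambda(x-u)>0$ for all $x\in C$ and $\lambda(d_i)\neq 0$ for all $i$. Rescale the $d_i$ so that they are small and $\lambda(d_i)<0$. Difference operators commute, and the one in direction $d_i$ kills $\varphi_i$. Thus
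\[
\sum_{J\subseteq\{1,\dots,q\}}(-1)^{|J|}\varphi\Big(x+\sum_{i\in J}d_i\Big)=0
\]
for all $x\in M_\qq$. Take $x\in C$ close to $u$, with $\lambda(x-u)<|\lambda(d_i)|$ for all $i$. Then $x$ is the only point in the sum that lies in $C$. So the sum equals $1$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:core}
Let $W$ be a regular integral scheme, projective over $O$, with function field $F(M)$. Let $B$ be a $\qq$-divisor on $W$, not necessarily effective, such that $L=-(K_W+B)$ is nef and big over $O$. Write $A=A_{W,B}$. Let $P\subset M_\rr$ be a polytope with $0\in\Int P$ and $P^\sharp\cap M=\{0\}$. Assume that:
\begin{enumerate}
\item[(a)] $A(v)\geq 0$ for every divisor $v$ over $W$, and $A(v)>0$ if $v$ is horizontal;
\item[(b)] $A(v)\leq 1$ for every prime divisor $v$ of $T_F$; and
\item[(c)] $A(v_\xi)\leq-\min_{u\in P}\langle u,\xi\rangle$ for every $0\neq\xi\in N$.
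\end{enumerate}
Then every divisor $v$ over $W$ with $A(v)=0$ is invariant.
\end{proposition}

\begin{proof}
Suppose that $A(v_0)=0$ for a divisor $v_0$ that is not invariant. We reach a contradiction in five steps.

\medskip
\textit{Step 1: We reduce to the case of a single log canonical place.}

Pass to a higher model and replace $B$ by its crepant pull-back. We may then assume that $v_0$ is a divisor on $W$, and that $L\sim_\qq L_0+G$ with $L_0$ ample and $G\geq 0$. We may also assume that one snc divisor $E$ contains the closed fiber and the supports of $B$, $B^\tor$, $G$ and all $\dv(\chi^m)$. For rational numbers $0<\delta\ll\epsilon\ll 1$ and $\mu$, set
\[
B'=B+\epsilon(B-B^\tor)+\delta G+\mu\dv(\tau).
\]
Since $K_W+B^\tor\sim 0$, the divisor $-(K_W+B')\sim_\qq(1+\epsilon-\delta)L+\delta L_0$ is ample. The log discrepancies of $(W,B')$ are
\[
A'(v)=(1+\epsilon)A(v)-\epsilon A^\tor(v)-\delta v(G)-\mu v(\tau).
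\]
They are positive on the horizontal components of $E$.

Choose $\mu$ so that the minimum of $A'(v)/v(\tau)$ over the vertical components of $E$ is zero. Let $S$ be a component that attains it. Because $\delta\ll\epsilon\ll 1$, we have $A(S)=0$, and $S$ maximizes $A^\tor(v)/v(\tau)$ among the vertical components with $A(v)=0$. As $A^\tor(v_0)>0$, it follows that $S$ is not invariant. Add a small positive multiple of $S$ to $B'$ and readjust $\mu$. This preserves ampleness and makes $S$ the only minimizer.

Condition (b) holds for $A'$, because $A^\tor=1$ on the prime divisors of $T_F$. Condition (c) holds for $A'$ and the polytope $(1+\epsilon)P$. Moreover, $(1+\epsilon)P^\sharp\cap M=\{0\}$ by compactness. After renaming, we may therefore assume that $L$ is ample and
\[
B=S+\sum_j(1-a_j)E_j,\qquad a_j>0,
\]
where $S$ is vertical and not invariant, and the $E_j$ are the other components of $E$.

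\medskip
\textit{Step 2: We define the twisted divisors and lift their sections.}

Define $\xi_j\in N_\qq$ by
\[
\langle m,\xi_j\rangle=\ord_{E_j}(\chi^m)-\frac{\ord_S(\chi^m)}{\ord_S(\tau)}\ord_{E_j}(\tau).
\]
Then $\sum_j\langle s,\xi_j\rangle E_j\sim_\qq 0$ for every $s\in M_\qq$. Put
\[
\ell_j(s)=a_j+\langle s,\xi_j\rangle,\qquad D_s=\sum_j\big(\lceil\ell_j(s)\rceil-1\big)E_j.
\]
Since $K_W+L=-B$, we have
\[
D_s-S\sim_\qq K_W+L+\sum_j\big(\lceil\ell_j(s)\rceil-\ell_j(s)\big)E_j.
\]
Vanishing on $W$ gives $H^1(W,D_s-S)=0$. Hence the restriction map
\begin{equation}\label{eq:lift}
H^0(W,D_s)\longrightarrow H^0(S,D_s|_S)
\end{equation}
is surjective. The scheme $S$ is smooth and projective of dimension $r$ over $\kappa$. Adjunction and vanishing on $S$ give
\[
\varphi(s):=\dim_\kappa H^0(S,D_s|_S)=\chi(S,D_s|_S).
\]

\medskip
\textit{Step 3: The function $\varphi$ is a finite sum of functions that are each invariant under a line.}

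For a set of indices $J$, let $S_J=S\cap\bigcap_{j\in J}E_j$. If $S_J=\emptyset$, then the product of the classes $E_j|_S$ with $j\in J$ is zero. So the Hirzebruch--Riemann--Roch formula gives
\[
\varphi=\sum_{J\,:\,S_J\neq\emptyset}\varphi_J,
\]
where $\varphi_J(s)$ is a polynomial in the integers $\lceil\ell_j(s)\rceil$ with $j\in J$. It suffices to show that the vectors $\xi_j$ with $j\in J$ do not span $N_\qq$ when $S_J\neq\emptyset$.

Suppose that they do. Then $|J|=r$. At a point $x\in S_J$, local equations $z_0,\dots,z_r$ of $S$ and of these $E_j$ form a regular system of parameters. Each of $\tau,\chi_1,\dots,\chi_r$ is a unit times a Laurent monomial in the $z_i$. The determinant of the exponent matrix is $\pm\ord_S(\tau)\det(\xi_j)_{j\in J}$, which is nonzero.

The forms $dy_1,\dots,dy_d,\dlog z_0,\dots,\dlog z_r$ are a basis of the logarithmic $1$-forms at $x$. Modulo the maximal ideal, the differential of a unit lies in the span of the $dy_i$. Therefore the form $\Omega$ of~\eqref{eq:Omega} generates the logarithmic top forms at $x$. In particular $A^\tor(S)=0$. This says that $S$ is invariant, contrary to Step 1.

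\medskip
\textit{Step 4: Every $g\in H^0(W,D_s)$ is an $F$-linear combination of the characters $\chi^m$ with $m+s\in P$.}

Let $g\neq 0$. We have $\ord_{E_j}(g)\geq 1-\lceil\ell_j(s)\rceil>-\ell_j(s)$, and $g$ has no other poles. So on the generic fiber of $W$, the divisor
\[
B-\dv(g)-\sum_j\langle s,\xi_j\rangle E_j
\]
has coefficients less than one, and its positive part has snc support. It is therefore sub-klt there. In other words,
\[
A(v)+v(g)+v(\chi^s)>0
\]
for every horizontal divisor $v$ over $W$, where $v(\chi^s)$ is defined by linearity in $s$.

If $v$ is a prime divisor of $T_F$, then (b) gives $v(g)>-1$. Hence $g\in F[M]$. Now let $\chi^m$ occur in $g$, and take $v=v_\xi$. By (c),
\[
\langle m+s,\xi\rangle\geq v_\xi(g)+\langle s,\xi\rangle>\min_{u\in P}\langle u,\xi\rangle.
\]
This holds for all $\xi\neq 0$, so $m+s\in P$.

\medskip
\textit{Step 5: We find a vertex near which $\varphi$ is an indicator function.}

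Let $C=\{s\in M_\rr\mid\ell_j(s)>0\text{ for all }j\}$. This is an open polyhedron containing $0$. A rational point $s$ lies in $C$ exactly when $D_s\geq 0$, that is, when $1\in H^0(W,D_s)$. By Step 4, the closure $\overline C$ is a polytope contained in $P$.

By Carath\'eodory's theorem, there is a convex combination $0=\sum_{i=0}^r\lambda_iu_i$ of vertices of $\overline C$. We may assume that $\lambda_0\geq 1/(r+1)$. Put $u=u_0$. Since $0\in P$, we get
\[
-u=\sum_{i=1}^r\frac{\lambda_i}{\lambda_0}u_i\in rP.
\]
Suppose that $m\in M$ and $m+u\in P$. Then $m$ lies both in $P+rP$ and in $P-P$, so $m=0$. Since $P$ is compact, the same conclusion holds with $u$ replaced by any point $s$ near $u$. For rational $s$ near $u$, Step 4 now gives $H^0(W,D_s)\subset F$.

An element of $F$ with order zero along $S$ is a unit of $O$, so its divisor on $W$ is zero. If $s\notin C$, then no such element is a section of $D_s$, and the map~\eqref{eq:lift} is zero. If $s\in C$, then $H^0(W,D_s)=O$, and the image of~\eqref{eq:lift} is $\kappa$. As~\eqref{eq:lift} is surjective, $\varphi$ agrees with the indicator function of $C$ near $u$. This contradicts Step 3 and Lemma~\ref{lem:corner}.
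\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ be the generic fiber. Assume first that (1) holds, and let $w$ be the valuation of a component of $\cX_0$. By Lemma~\ref{lem:extend}, we must show that $w$ is invariant.

The restriction of a divisorial valuation to a subfield is divisorial or trivial~\cite[Lemma 4.1]{BHJ17}. Since $w(t)>0$, the restriction $w|_F$ is divisorial. So its valuation ring $O$ is the local ring of a prime divisor on a normal projective $\dd$-scheme $Z$ with function field $F$.

Let $\mathcal{W}\to\cX$ be a projective resolution that also maps to $Z$. Put $W=\mathcal{W}\times_Z\Spec O$, and let $B$ be the restriction to $W$ of the crepant pull-back of $\Delta+\cX_0$. The divisor $-(K_W+B)$ comes from the pull-back of an ample divisor under a birational morphism. Hence it is nef and big over $O$.

We check the conditions of Proposition~\ref{prop:core}. A horizontal divisor over $W$ is a divisor over $X$, so (a) follows from Definition~\ref{def:deg}. Condition (b) holds because prime divisors of $T_F$ are prime divisors of $X$ and $\Delta\geq 0$. Condition (c) is Lemma~\ref{lem:moment}. Since $A_{W,B}(w)=0$, the valuation $w$ is invariant.

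Now assume (2). The origin is a rational convex combination of weights. So a product of sections of pure weight gives a nonzero section $\sigma$ of $-k(K_X+\Delta)$ of weight zero, for some sufficiently divisible $k$. As $\cX_0$ is prime, we can multiply $\sigma$ by a power of $t$ so that it extends to $\cX$ and does not vanish along $\cX_0$. Let $\Gamma=\frac1k\dv(\sigma)$.

For small rational $\epsilon>0$, the pair $(\cX,\Delta+\epsilon\Gamma)$ is a klt degeneration, and $T$ acts on its generic fiber. By~\eqref{eq:order}, we have $v_\xi(\Gamma)=A_{X,\Delta}(v_\xi)$. So the new moment polytope is $(1-\epsilon)P$, by Lemma~\ref{lem:moment}. Since $(1-\epsilon)P^\sharp\subset\Int P^\sharp$, case (1) applies.
\end{proof}

\section{Degenerations of toric Fano varieties}\label{sec:toric}

In this section $X$ is a toric Fano variety of dimension $n$, and $T$ is its big torus. Thus $F=K$, $O=R$ and $\omega=\dlog\chi_1\wedge\dots\wedge\dlog\chi_n$. If $\nu_1,\dots,\nu_p$ are the primitive generators of the rays of the fan, then
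\[
P=\{u\in M_\rr\mid\langle u,\nu_i\rangle\geq-1\text{ for all }i\},\qquad h^0(X,-kK_X)=|kP\cap M|.
\]
For a component $w$ of $\cX_0$, the number $A^\tor(w)$ is the order of vanishing of the relative form $\omega$ along $w$.

\begin{lemma}\label{lem:product}
Let $\cX$ be a klt degeneration of $X$. If $w=\ord_{\cX_0}$ is invariant, then $\cX\simeq X\times\dd$.
\end{lemma}

\begin{proof}
Translating by a point of $T(K)$, we may assume that $w(\chi^m)=0$ for all $m$. Since $A^\tor(w)=0$, the section $f\omega^{-k}$ is regular along $\cX_0$ exactly when $w(f)\geq 0$, that is, when $f\in R[M]$. So the anticanonical ring of $\cX$ is that of $X$ tensored with $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:toric}]
The numbers $\langle m,\nu_i\rangle$ are integers for $m\in M$. Hence $\Int((n+1)P)\cap M=nP\cap M$. Statement (1) now follows from Theorem~\ref{thm:main}(2) and Lemmas~\ref{lem:extend} and~\ref{lem:product}. Statement (2) follows from Theorem~\ref{thm:main}(1), because a faithful action of an $n$-dimensional torus on an irreducible $n$-fold has a dense orbit.
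\end{proof}

In the opposite direction, we use the classical degeneration of a variety to a cone over a hypersurface. Let $\cc[x_1,\dots,x_p]$ be the Cox ring of $X$.

\begin{lemma}\label{lem:cone}
Let $G$ be a homogeneous element of the Cox ring that is not a monomial, and assume that the hypersurface $\{G=0\}\subset\mathbb{A}^p$ is klt. Let $y$ be a variable of the same degree as $G$, and let $\rho\geq 1$. Put
\[
\mathcal{S}=R[x_1,\dots,x_p,y]/(G-t^\rho y),\qquad\cX=\Proj\bigoplus_{k\geq 0}\mathcal{S}_{-kK_X}.
\]
Then $\cX$ is a klt degeneration of $X$. The valuation $w=\ord_{\cX_0}$ satisfies $w(\chi^m)=0$ for all $m$, and $A^\tor(w)=\rho$. If $x^\alpha$ is a monomial of $G$, then $t^{-\rho}G/x^\alpha$ restricts to a non-constant function on $\cX_0$.
\end{lemma}

\begin{proof}
The rings $\mathcal{S}$ and $\mathcal{S}/t$ are normal domains. So $\cX$ and $\cX_0$ are normal and integral. The generic fiber is $X_K$.

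Let $\sigma=x_1\cdots x_p$, $g=G/x^\alpha$ and $y'=y/x^\alpha$. The open set $\{\sigma\neq 0\}\subset\cX$ is
\[
\Spec R[M][y']/(g-t^\rho y').
\]
Its central fiber is $\{g=0\}\times\mathbb{A}^1$, which is non-empty. By the residue formula, its relative canonical sheaf is generated by $t^{-\rho}\omega$. This proves the claims about $w$.

It also shows that $-\dv(t^{-\rho}\omega)$ is the closure of the toric boundary of $X_K$. This closure is the ample $\qq$-Cartier divisor $\dv(\sigma)$. Hence $-K_\cX$ is $\qq$-Cartier and ample.

Locally, $\cX_0$ is the quotient of an affine klt variety by a diagonalizable group. Reductive quotients of klt varieties are of klt type~\cite{BGLM24}. Since $K_{\cX_0}=K_\cX|_{\cX_0}$ is $\qq$-Cartier, the variety $\cX_0$ is klt. By inversion of adjunction~\cite[Theorem 5.50]{KM98}, the pair $(\cX,\cX_0)$ is plt.
\end{proof}

We also need to control derivatives. For $\xi\in N$, let $\partial_\xi$ be the $K$-linear derivation with $\partial_\xi\chi^m=\langle m,\xi\rangle\chi^m$.

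\begin{lemma}\label{lem:derivation}
Let $\cX$ be a klt degeneration of $X$, and let $w=\ord_{\cX_0}$. Then $w(\partial_\xi g)\geq w(g)-A^\tor(w)$ for all $g\in K(M)$.
\end{lemma}

\begin{proof}
At the generic point of $\cX_0$, the module $\Omega^1_{\cX/\dd}$ is free. It contains the forms $\dlog\chi_i$, because each $\chi_i$ is a unit times a power of $t$. Their wedge product vanishes to order $A^\tor(w)$. By Cramer's rule, the dual vector fields have poles of order at most $A^\tor(w)$, and hence so does $\partial_\xi$. Now write $g$ as a unit times a power of $t$, and use $\partial_\xi t=0$.
\end{proof}

\section{Degenerations of weighted projective spaces}\label{sec:wps}

Let $a=(a_0,\dots,a_n)$ be well-formed, which means that any $n$ of the weights have greatest common divisor one. For $X=\pp(a)$ we have
\[
M=\Big\{m\in\zz^{n+1}\Bigm|\sum m_ia_i=0\Big\},\qquad P=\{u\in M_\rr\mid u_i\geq-1\text{ for all }i\}.
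\]
A nonzero $m\in M$ is called a \emph{relation}. Its \emph{depth} is the positive integer $\max_i(-m_i)$. Thus $m\in kP$ if and only if $m$ has depth at most $k$.

\begin{proof}[Proof of Corollary~\ref{cor:monomials}]
Suppose that a relation $m$ lies in $\Int(P-P)$. Write $m=u'-u$ with $u,u'\in\Int P$. The positive part $m^+$ of $m$ satisfies $m_i^+<u_i'+1$ for all $i$. So the distinct monomials $x^{m^+}$ and $x^{m^+-m}$ have the same degree, and this degree is less than $\sum a_i$. This is excluded by the hypothesis. We conclude by Theorem~\ref{thm:main}(2) and Lemmas~\ref{lem:extend} and~\ref{lem:product}.
\end{proof}

From now on $n\geq 2$. We first treat the case of a single relation of small depth.

\begin{proposition}\label{prop:binomial}
Let $m=(-1,-1,m_2,\dots,m_n)$ be a relation with $m_2,\dots,m_n\geq 0$ and $m_2+\dots+m_n\geq 2$. Put
\[
Y=\{x_0x_1=x_2^{m_2}\cdots x_n^{m_n}\}\subset\pp(a_0,\dots,a_n,a_0+a_1).
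\]
\begin{enumerate}
\item The variety $Y$ is a klt limit of $\pp(a)$, and $Y\not\simeq\pp(a)$.
\item If every relation of depth at most $n$ is a multiple of $m$, then $\pp(a)$ and $Y$ are the only klt limits of $\pp(a)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G=x_0x_1-x_2^{m_2}\cdots x_n^{m_n}$. The affine hypersurface $\{G=0\}$ is normal, toric and Gorenstein, hence klt. For each $\rho\geq 1$, Lemma~\ref{lem:cone} gives a klt degeneration $\cX_\rho$ with limit $Y$.

Consider a prime divisor on the affine cone over $Y$. At its generic point, at most one of $x_0,x_1,y$ vanishes, and at most one of $x_2,\dots,x_n$ vanishes. Since $a$ is well-formed, $\mathbb{G}_m$ acts freely there. Hence $\oo_Y(1)$ is a Weil divisor class with section ring $\cc[x,y]/(G)$. Its top self-intersection is $1/(a_0\cdots a_n)$. If $Y\simeq\pp(a)$, then $\oo_Y(1)$ must be the ample generator of the class group, and its section ring is a polynomial ring. But $\cc[x,y]/(G)$ is singular at the origin. This proves (1).

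For (2), let $T'\subset T$ be the kernel of $z=\chi^m$. This is a torus of rank $n-1$ with character lattice $M/\zz m$. Its moment polytope $P'$ is the image of $P$. Suppose that the class of $m'\in M$ lies in $\Int(nP')$. Then $m'+\lambda m\in\Int(nP)$ for some real $\lambda$. Since $0$ and $m$ lie in $P$, we get
\[
m'+\lceil\lambda\rceil m\in\Int((n+1)P).
\]
This vector is zero or has depth at most $n$, so $m'\in\zz m$. Thus Theorem~\ref{thm:main}(2) applies to $T'$.

Let $\cX$ be a klt degeneration of $\pp(a)$, and let $w=\ord_{\cX_0}$. We have shown that $w$ is invariant for $T'$. So $w$ is determined by its values on characters and by its restriction to the field of invariants $K(z)$. This restriction is divisorial. After a finite base change, it is therefore the Gauss valuation in the coordinate $(z-\alpha)/t^\rho$, for some $\alpha\in K$ and $\rho\in\zz$.

If $\ord_t\alpha\geq\rho$, we may take $\alpha=0$. Then $w$ is invariant for $T$, and the degeneration is trivial by Lemma~\ref{lem:product}.

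Otherwise, translate by a point of $T(K)$ so that $\alpha=1$, $\rho\geq 1$, and $w$ vanishes on all characters. The family $\cX_\rho$ is $T'$-equivariant, and $G/(x_0x_1)=1-z$. By Lemma~\ref{lem:cone}, the valuation of its central fiber has the same description as $w$. So $\cX$ and $\cX_\rho$ are isomorphic in codimension one. Both have ample anticanonical divisor, so they are isomorphic.
\end{proof}

Fix an integer $I$ as in Theorem~\ref{thm:birkar}. Passing to a multiple, we assume that $I\geq n\geq 2$. We call a relation \emph{short} if its depth is at most $I$. The next proposition shows that two kinds of short relations do not produce degenerations.

\begin{proposition}\label{prop:harmless}
In each of the following cases, $\pp(a)$ has no non-trivial klt degenerations:
\begin{enumerate}
\item every short relation $m$ satisfies $m_1,\dots,m_n\geq 0$;
\item every short relation is a positive multiple of one primitive relation of depth at least two.
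\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cX$ be a klt degeneration, let $w=\ord_{\cX_0}$, and take $\Gamma$ as in Theorem~\ref{thm:birkar}. Write $I(\cX_0+\Gamma)=IB^\tor+\dv(f)$. Since $\Gamma\geq 0$, the function $f$ is a $K$-linear combination of characters in $IP$. The log discrepancy of $(\cX,\cX_0+\Gamma)$ at $v$ is $A^\tor(v)-v(f)/I$. Hence
\begin{equation}\label{eq:complement}
v(f)\leq I\,A^\tor(v)\quad\text{for all }v,\qquad w(f)=I\,A^\tor(w).
\end{equation}

In case (1), define $\xi\in N$ by $\langle m,\xi\rangle=-m_0$. In case (2), choose $\xi\in N$ with value one on the given primitive relation. Then
\[
f=c+\sum_{j\in J}f_j,\qquad c\in K,\qquad\partial_\xi f_j=jf_j.
\]
Here $J=\{1,\dots,I\}$ in case (1), and $J=\{1,\dots,\lfloor I/2\rfloor\}$ in case (2). Apply~\eqref{eq:complement} to the invariant valuation with $v(t)=1$ and $v(\chi^m)=q\langle m,\xi\rangle$, for $q\gg 0$. We find that $c\neq 0$ and $\ord_tc\leq 0$.

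In case (1), the divisor $I\Gamma$ is defined on the generic fiber by
\[
(x_0\cdots x_n)^If=(x_1\cdots x_n)^I\big(cx_0^I+g_1x_0^{I-1}+\dots+g_I\big),
\]
where $g_j\in K[x_1,\dots,x_n]$ has degree $ja_0$. Take $x_0+g_1/(Ic)$ as a new coordinate in place of $x_0$, and repeat the construction in the new coordinates. Then $f_1=0$, so we may remove $1$ from $J$.

In both cases we now have $|J|\leq I-1$. The operator $\prod_{j\in J}(\partial_\xi-j)$ sends $f$ to a nonzero integer multiple of $c$. By Lemma~\ref{lem:derivation} and~\eqref{eq:complement},
\[
0\geq w(c)\geq w(f)-(I-1)A^\tor(w)=A^\tor(w).
\]
So $w$ is invariant, and Lemma~\ref{lem:product} applies.
\end{proof}

It remains to count. We call a relation $m$ \emph{marked} if
\[
m_0\neq 0,\qquad|m_0|,|m_1|\leq I,\qquad|m_l|a_l\leq nIa_0\quad\text{for all }l.
\]

\begin{lemma}\label{lem:marked}
If $\pp(a)$ has a non-trivial klt degeneration, then after permuting the weights there is a relation that is both short and marked.
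\end{lemma}

\begin{proof}
Let $m$ be short with $m_0<0$, and suppose that $a_0$ is the largest weight at which $m$ is negative. The negative terms of $\sum m_la_l$ add up to at least $-nIa_0$. So $|m_l|a_l\leq nIa_0$ for all $l$. Thus we only need to arrange that $|m_1|\leq I$.

If some short relation has two negative entries, this is immediate. Otherwise, by Proposition~\ref{prop:harmless}(1), there are two short relations whose negative entries are in different positions. Label these positions $0$ and $1$, with $a_0\leq a_1$, and let $m$ be the relation with $m_0<0$. Then $0\leq m_1a_1\leq Ia_0$, so $m_1\leq I$.
\end{proof}

In the next lemma, $a$ ranges over all of $\{1,\dots,H\}^{n+1}$. We write $\Lambda=\log H$ and
\[
V(a)=\prod_{l=2}^n\frac{H}{a_l}.
\]
A \emph{marked pair} is a pair $(a,m)$ in which $m$ is a marked relation of $a$. It is \emph{redundant} if $a$ has a short relation that is not proportional to $m$. Implied constants depend only on $n$, unless indicated.

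\begin{lemma}\label{lem:count}
The following estimates hold.
\begin{enumerate}
\item There are $O(H^n\Lambda^{n-1})$ marked pairs.
\item There are $O(H^n\Lambda^{n-2})$ marked pairs with $|m_l|\leq I$ for some $l\geq 2$.
\item There are $o(H^n\Lambda^{n-1})$ redundant marked pairs with $V(a)\leq H^{1/2}$.
\item There are $o(H^n\Lambda^{n-1})$ tuples $a$ that occur in a redundant marked pair.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $a_1,\dots,a_n$, there are $O(V(a))$ choices for $m$, and each determines $a_0$. Summing $V(a)$ over $a_1,\dots,a_n$ gives (1). In (2), the factor $H/a_l$ is replaced by $O(1)$, which saves one factor of $\Lambda$.

Fix $0<\epsilon\leq 1/2$. We claim that there are $O_\epsilon(H^n)$ redundant marked pairs with $V(a)\leq H^{1-\epsilon}$. This gives (3).

If $a_0\leq H/\Lambda$, then each pair $(a_l,m_l)$ with $l\geq 1$ has $O(H)$ possible values. So there are $O(H^n)$ such marked pairs.

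Suppose that $a_0>H/\Lambda$, and let $m'$ be a short relation not proportional to $m$. Then $|m'_l|a_l\leq nIH$ for all $l$, so $|m_0'|=O(\Lambda)$. The relation $m''=m_0'm-m_0m'$ satisfies $m_0''=0$ and $|m_l''|a_l=O(H\Lambda)$. If $m''$ has $k$ nonzero entries, then the $k$ nonzero integers $m_l''a_l$ add up to zero. So they have $O((H\Lambda)^{k-1})$ possible values. Each of them has $H^{o(1)}$ divisors. The other $n-k$ weights among $a_1,\dots,a_n$ have $H^{n-k}$ possible values. Hence there are $H^{n-1+o(1)}$ possibilities for $(a_1,\dots,a_n)$. Each gives $O(H^{1-\epsilon})$ marked pairs, and the claim follows.

For (4), two ranges remain. The range $H^{1-\epsilon}<V(a)\leq H$ is the range $H^{n-2}\leq a_2\cdots a_n<H^{n-2+\epsilon}$. Summing $V(a)$ over it, first in $a_2$, we get $O(H^n(1+\epsilon\Lambda)\Lambda^{n-2})$ marked pairs. If $V(a)>H$, then $a_2<H^{n-2}/(a_3\cdots a_n)$. There are only $O(H^n\Lambda^{n-2})$ such tuples $a$ altogether. So the number of tuples in (4) is $O(\epsilon H^n\Lambda^{n-1})+O_\epsilon(H^n\Lambda^{n-2})$. Since $\epsilon$ is arbitrary, (4) follows.
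\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wps}]
The upper bound in (1) follows from Lemma~\ref{lem:marked} and Lemma~\ref{lem:count}(1).

\medskip
\textit{Step 1: The lower bound.}

Choose a positive integer $a_1\leq H/8$. For $2\leq l\leq n$, choose positive integers $a_l,m_l$ with
\[
H^{1-1/(2n)}\leq a_l\leq H^{1-1/(4n)},\qquad\frac{H}{2n}\leq m_la_l\leq\frac{H}{n}.
\]
The number of choices has order $H^n\Lambda^{n-1}$. Put $b=\sum_{l\geq 2}m_la_l$ and $a_0=b-a_1$. Then $H/4\leq b\leq H$, so $a_1\leq a_0\leq H$. The relation $m=(-1,-1,m_2,\dots,m_n)$ is short and marked, and $V(a)\leq H^{1/2}$.

If $\gcd(a_1,b)=1$, then $a$ is well-formed. Indeed, by the relation, a common divisor of any $n$ of the weights divides both $a_0$ and $a_1$.

Make the choices uniformly at random. The probability that a prime $p$ divides $a_1$ is at most $1/p$, independently of $b$. Let $p\leq\Lambda^2$. Each value of $a_2$ occurs with $H/(2na_2)+O(1)$ consecutive values of $m_2$. Hence $p\mid a_2$ has probability $1/p+O(H^{-1/(4n)})$. Conditionally on $p\nmid a_2$, the event $p\mid b$ also has probability $1/p+O(H^{-1/(4n)})$. So $p$ divides both $a_1$ and $b$ with probability at most $2/p^2+O(H^{-1/(4n)})$.

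The integer $b$ has at most $2\Lambda$ prime factors. The probability that one of those exceeding $\Lambda^2$ divides $a_1$ is therefore at most $2/\Lambda$. Altogether, for large $H$, the probability that $\gcd(a_1,b)>1$ is at most
\[
2\sum_p\frac1{p^2}+o(1)<0.91.
\]

Thus a positive proportion of our pairs $(a,m)$ have $a$ well-formed. These tuples lie in $\mathcal{E}_n(H)$ by Proposition~\ref{prop:binomial}(1). Two different pairs with the same $a$ are both redundant. By Lemma~\ref{lem:count}(3), we may discard all redundant pairs. The lower bound follows.

\medskip
\textit{Step 2: The classification.}

Discard the tuples that, after some permutation, occur in parts (2) or (4) of Lemma~\ref{lem:count}. By Step 1, this removes $o(|\mathcal{E}_n(H)|)$ tuples. Let $a\in\mathcal{E}_n(H)$ be one of the remaining tuples.

By Lemma~\ref{lem:marked}, we may assume that $a$ has a short marked relation $m$, which we may take to be primitive. Every short relation is proportional to $m$, and $m_l>I$ for all $l\geq 2$. In particular no negative multiple of $m$ is short. By Proposition~\ref{prop:harmless}(1), the relation $m$ has two negative entries. By Proposition~\ref{prop:harmless}(2), it has depth one. So $m_0=m_1=-1$. Since $I\geq n$, Proposition~\ref{prop:binomial}(2) completes the proof.
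\end{proof}

\section{Examples and Questions}\label{sec:examples}

We test the constants in the main theorems, and then record what remains open.

\begin{example}\label{ex:sharp}
Both parts of Theorem~\ref{thm:main} are sharp in every rank. For a rational number $0<\theta<1$, consider
\[
\cX=\{x_0+\dots+x_r=ty\}\subset\pp^{r+1}\times\dd,\qquad\Delta=(1-\theta)\sum_{i=0}^r\{x_i=0\}.
\]
The generic fiber is $\pp^r$ with $1-\theta$ times its toric boundary. Here $M=\{m\in\zz^{r+1}\mid\sum m_i=0\}$, and the moment polytope is $P=\{u\mid u_i\geq-\theta\text{ for all }i\}$. Thus $P^\sharp$ contains a nonzero lattice point if and only if $(r+1)\theta\geq 1$. Its interior contains one if and only if $(r+1)\theta>1$.

On the central fiber $\pp^r$, the $r+1$ hyperplanes pass through one point and are otherwise in general position. The blow-up of this point is a log resolution, and the divisor over the point has log discrepancy
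\[
r-(r+1)(1-\theta)=(r+1)\theta-1.
\]
So $(\cX,\Delta)$ is a log Fano degeneration when $(r+1)\theta\geq 1$, and it is klt when $(r+1)\theta>1$. The functions $x_i/x_0$ have order zero along $\cX_0$, while their sum has order one. By Lemma~\ref{lem:extend}, the action does not extend.
\end{example}

\begin{example}\label{ex:n-2}
For $n\geq 3$, we construct a toric Fano $n$-fold with $h^0(-(n-2)K_X)=1$ that has a non-trivial klt degeneration. Let $N=\zz^{n+1}/\zz(1,\dots,1)$. The primitive vectors
\[
\nu=(n-1)e_j+e_k,\qquad j\neq k,
\]
form one orbit of the symmetric group. So they are the vertices of a polytope with the origin in its interior, and they define a toric Fano variety $X$.

Suppose that $0\neq m\in(n-2)P\cap M$, and let $m_j=-q<0$ be its smallest coordinate. For $k\neq j$ we get $m_k\geq(n-1)q-(n-2)\geq q$. This contradicts $\sum m_i=0$. Hence $h^0(-(n-2)K_X)=1$.

For $0\leq i\leq n$, let $x^{\alpha_i}$ be the monomial of the Cox ring in which the exponent of $x_\nu$ is the $i$-th coordinate of $\nu=(n-1)e_j+e_k$. These monomials have the same degree. Put $G=\sum_ix^{\alpha_i}$. The $\alpha_i$ are affinely independent, so the pair $(\mathbb{A}^p,\{G=0\})$ has a toric log resolution. Every coordinate of the barycenter of the $\alpha_i$ equals $n/(n+1)$. Hence the toric divisor given by a nonzero vector $\eta\geq 0$ has log discrepancy
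\[
\sum_\nu\eta_\nu-\min_i\langle\alpha_i,\eta\rangle\geq\frac1{n+1}\sum_\nu\eta_\nu>0.
\]
So the pair is plt, and $\{G=0\}$ is klt. Lemma~\ref{lem:cone}, with $\rho=1$, gives a klt degeneration $\cX$ of $X$.

Suppose that $\cX_0\simeq X$, and let $\mathcal{B}$ be the closure of the toric boundary of the generic fiber. Since $h^0(-K_X)=1$, the divisor $\mathcal{B}|_{\cX_0}$ is the toric boundary of $\cX_0$. By inversion of adjunction~\cite{Kaw07}, the pair $(\cX,\mathcal{B}+\cX_0)$ is log canonical. But $\mathcal{B}+\cX_0=B^\tor+\cX_0$, so this pair has negative log discrepancy at every invariant vertical divisor. Hence the degeneration is non-trivial.
\end{example}

\begin{example}
Corollary~\ref{cor:monomials} gives explicit examples in every dimension. Let $c\geq(n+2)^{n+1}$ be such that the weights $a_i=c+(n+2)^i$, for $0\leq i\leq n$, are well-formed. A monomial $x^e$ of degree less than $\sum a_i$ has $\sum e_i\leq n+1$. Its degree modulo $c$ is $\sum e_i(n+2)^i$, which determines $e$. So $\pp(a)$ has no non-trivial klt degenerations.
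\end{example}

Theorem~\ref{thm:toric} and Example~\ref{ex:n-2} leave one value undecided.

\begin{question}
Let $X$ be a toric Fano variety of dimension $n\geq 3$ with $h^0(-(n-1)K_X)=1$. Is every klt Fano degeneration of $X$ trivial?
\end{question}

All the non-trivial degenerations of varieties constructed in this article come from Lemma~\ref{lem:cone}. This suggests an exact criterion.

\begin{question}\label{q:criterion}
Let $X$ be a toric Fano variety that has a non-trivial klt Fano degeneration. Must its Cox ring contain a homogeneous element that defines a singular klt hypersurface?
\end{question}

By Theorem~\ref{thm:wps}, the answer is yes for almost all of the weighted projective spaces that degenerate.

\end{document}
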